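\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Pj}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
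\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sa}{\mathsf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\lL}{\lesssim_L}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Convergence to equilibrium for SdNLW on the plane]
{Convergence to equilibrium for the hyperbolic $\Phi^4_2$ model on the plane throughout the high-temperature phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wick ordered stochastic damped wave equation on $\R^2$, with space-time white noise and a defocusing polynomial nonlinearity. We assume that the periodic Gibbs measures satisfy a logarithmic Sobolev inequality uniformly in the volume. We show that the solution converges in law to the infinite-volume Gibbs measure, from every initial datum of locally finite energy and polynomial growth, and from every such perturbation of the free field. In particular, the latter class contains no other invariant measure. For the $\Phi^4_2$ model this covers the whole high-temperature phase, and the convergence is exponential. The proof adapts the Holley--Stroock method to the wave equation, which answers a question of Barashkov, Di Ges\`u and Laarne.
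\end{abstract}

\maketitle

\section{Introduction}

We study the stochastic damped nonlinear wave equation (SdNLW) on the whole plane:
\begin{equation}\label{SdNLW}
\cL u+P'(u)=\sqrt2\,\xi,\qquad \cL:=\dt^2+\dt+1-\Delta,\qquad (t,x)\in\R_+\times\R^2 .
\end{equation}
Here $\xi$ is a space-time white noise, and $P(x)=\sum_{j=0}^ka_jx^j$ is a real polynomial of degree $k=2m+2\ge4$ with $a_k>0$. After renormalization, \eqref{SdNLW} is the hyperbolic $P(\Phi)_2$ model, that is, the kinetic Langevin equation for the $P(\Phi)_2$ field.

Our aim is to show that, at high temperature, this dynamics forgets its initial state. Invariant Gibbs dynamics on $\R^2$ were constructed by Oh, Tolomeo, Wang and Zheng \cite{OTWZ}. Barashkov, Di Ges\`u and Laarne \cite{BDL} recently obtained volume-independent relaxation rates for initial laws with an $L^2$ density with respect to the Gibbs measure. They point out that this is very restrictive in infinite volume. They ask about more general initial laws, and whether the uniqueness method of Holley and Stroock \cite{HS} can be adapted to the wave equation. We answer both questions for \eqref{SdNLW}.

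\subsection{Renormalized Gibbs measures}

Let $H_j(x;c)=e^{-c\partial_x^2/2}x^j$, $c\in\R$, be the Hermite polynomials. For a polynomial $Q=\sum q_jx^j$ we set $Q(x;c):=\sum q_jH_j(x;c)$, so that
\begin{equation}\label{taylor}
Q(x+y;c)=\sum_{j\ge0}\frac1{j!}Q^{(j)}(x;c)\,y^j .
\end{equation}
Let $\T_L^2=(\R/L\Z)^2$, where $L$ is always a power of $2$. Let $\mu_L$ be the centred Gaussian measure with covariance $(1-\Delta)^{-1}$ on $\T_L^2$, and $\Pj_N$ the projection onto the frequencies $n\in\frac{2\pi}L\Z^2$ with $|n|\le N$. With $\jb n=(1+|n|^2)^{1/2}$, put
\[
\sigma_N:=L^{-2}\sum_{|n|\le N}\jb n^{-2},\qquad V_N(u):=\int_{\T_L^2}P(\Pj_Nu;\sigma_N)\,dx .
\]
The sequence $V_N$ converges in $L^2(\mu_L)$ to a limit $V$, and the Gibbs measure is $\rho_L:=Z^{-1}e^{-V}\mu_L$. An arrow over a measure, as in $\vec\mu_L$ or $\vec\rho_L$, denotes its product with the white noise measure for the velocity. The renormalized equation on $\T_L^2$ leaves $\vec\rho_L$ invariant \cite{GKOT}, and we write $\cP^L_t$ for its Markov semigroup on $L^2(\vec\rho_L)$.

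We use the following two conditions.

\smallskip
\noindent{\bf (LS)} There is $\gamma>0$ such that, for all large $L$ and every $C_b^\infty$ function $F$ of finitely many Fourier coefficients with $\int F^2d\rho_L=1$,
\[
\int F^2\log F^2\,d\rho_L\le\frac2\gamma\int\|\nabla F\|_{L^2(\T_L^2)}^2\,d\rho_L .
\]

\noindent{\bf (SG)} There are $C,\lambda_0>0$ such that, for all large $L$, all $t\ge0$ and all $\cO\in L^2(\vec\rho_L)$,
\[
\|\cP_t^L\cO-\vec\rho_L(\cO)\|_{L^2(\vec\rho_L)}\le Ce^{-\lambda_0t}\|\cO\|_{L^2(\vec\rho_L)} .
\]

For $P(x)=\lambda x^4$, one says that $\lambda>0$ lies in the \emph{high-temperature phase} if the susceptibility $\delta^2\sum_x\E[u(0)u(x)]$ of the approximation of $\rho_L$ on the lattice of mesh $\delta$ is bounded uniformly in $\delta$ and $L$. All small $\lambda$ have this property. We quote the following result; see \cite[Remark 1.2]{BDL} for the passage from the lattice to the continuum in (LS).

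\begin{proposition}[\cite{BD} for (LS), {\cite[Theorem 1.1]{BDL}} for (SG)]\label{P:known}
If $P(x)=\lambda x^4$ and $\lambda$ lies in the high-temperature phase, then {\rm(LS)} and {\rm(SG)} hold.
\end{proposition}

\subsection{Long-time theory for the renormalized SdNLW}

Throughout the paper we fix
\[
0<\eps\le\frac1{100k^3},\qquad s:=1-\eps .
\]
We write $\cH^a=H^a\times H^{a-1}$ and $\vec u=(u,\dt u)$. On the open ball $B_\ell\subset\R^2$, the norm of $H^a(B_\ell)$ is the infimum of the norms of all extensions. Let $S(t)$ be the propagator of $\cL$, and let $\psi$ solve $\cL\psi=\sqrt2\,\xi$ with zero data. The noise is white with respect to a filtration $(\cF_t)$, and all initial data are $\cF_0$-measurable.

Let $\vec w_0$ be a random element of $\cH^s_\loc(\R^2)$. We consider two kinds of initial conditions.
\begin{itemize}
\item \emph{Cold start}: $\vec u(0)=\vec w_0$, and we set $z:=\psi$.
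\item \emph{Thermal start}: $\vec u(0)=\vec g+\vec w_0$, and we set $\vec z(t):=S(t)\vec g+\vec\psi(t)$. Here $\vec g=(\jb\nabla^{-1}\zeta_0,\zeta_1)$, where $\zeta_0,\zeta_1$ are independent white noises on $\R^2$. The perturbation $\vec w_0$ may depend on $\vec g$ in any way.
\end{itemize}
As in \cite{GKO,GKOT}, the Wick power $\wick{z^j}$ is the limit of $H_j(z_\delta;\E z_\delta^2)$ along spatial mollifications $z_\delta$ of $z$. The renormalized equation is defined by the first order expansion $u=z+w$, where
\begin{equation}\label{weq}
\cL w+\sum_{j=0}^{k-1}\frac1{j!}\,\wick{P^{(j+1)}(z)}\,w^j=0,\qquad \vec w(0)=\vec w_0 .
\end{equation}
For a thermal start the renormalization does not depend on time.

For two laws on $\cH^{-\eps}_\loc(\R^2)$, let $\dist_\ell(\nu,\nu'):=\sup_\cO|\nu(\cO)-\nu'(\cO)|$, where $\cO$ ranges over the $1$-Lipschitz functions on $\cH^{-\eps}(B_\ell)$ with $|\cO|\le1$.

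\begin{theorem}\label{T:general}
Consider a cold or a thermal start.

\noindent{\rm(i)} Almost surely, \eqref{weq} has a unique solution $\vec w\in C(\R_+;\cH^s_\loc(\R^2))$.

\noindent{\rm(ii)} Assume {\rm(LS)}. Then $\vec\rho_L$ converges weakly on $\cH^{-\eps}_\loc(\R^2)$ to a limit $\vec\rho_\infty$. For each $\alpha\ge1$ there are $C,c>0$, independent of $\vec w_0$, such that for all $t\ge2$
\[
\dist_t\big(\Law(\vec u(t)),\vec\rho_\infty\big)\le\PP\big(\|\vec w_0\|_{\cH^s(B_{3t})}>t^\alpha\big)+C\exp\Big(-\frac{ct}{(\log t)^{2m+1}}\Big).
\]

\noindent{\rm(iii)} If {\rm(SG)} holds as well, the last term can be replaced by $Ce^{-ct}$.
\end{theorem}

We call $\vec w_0$ \emph{tempered} if, almost surely, $\|\vec w_0\|_{\cH^s(B_\ell)}$ grows at most polynomially in $\ell$. No moment bound and no translation invariance are required. Proposition \ref{P:known} and Theorem \ref{T:general} give our main result.

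\begin{theorem}\label{T:main}
Let $P(x)=\lambda x^4$, with $\lambda$ in the high-temperature phase. For every cold or thermal start with tempered $\vec w_0$, the law of $\vec u(t)$ converges weakly to $\vec\rho_\infty$ as $t\to\infty$. If $\vec w_0$ is deterministic, then
\[
\dist_t\big(\Law(\vec u(t)),\vec\rho_\infty\big)\le Ce^{-ct}
\]
for $t\ge2$, with $C,c>0$ depending on the growth of $\vec w_0$. In particular, every invariant measure of the form $\Law(\vec g+\vec w_0)$, with $\vec w_0$ tempered, is equal to $\vec\rho_\infty$.
\end{theorem}

\begin{remark}
For the parabolic $\Phi^4_2$ equation on $\R^2$, Bauerschmidt, Dagallier and Weber \cite{BDW} proved uniqueness of the invariant measure in the high-temperature phase by the Holley--Stroock method. See \cite{DHYZ} for $\Phi^4_3$ at weak coupling. For the wave equation on the torus, Tolomeo \cite{To2} proved ergodicity of the Gibbs measure, and uniqueness among invariant measures under which $\wick{P'(u)}$ has a first moment. To our knowledge, no uniqueness theorem was available for \eqref{SdNLW} on the plane, and convergence from zero data was unknown even for small $\lambda$. A restriction on the temperature is to be expected because of the phase transition \cite{GJS}.
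\end{remark}

\begin{remark}
Our uniqueness class contains the natural analogue of the class in \cite{To2}. Suppose that $u$ is a stationary solution for $t\in\R$, and that $\E\|\vec u(0)\|_{\cH^{-\eps}(B_\ell)}$ and $\E\|\wick{P'(u(0))}\|_{H^{-\eps}(B_\ell)}$ grow polynomially. Then Duhamel's formula from $t=-\infty$ writes $\vec u(0)$ as a free field plus a tempered element of $\cH^s_\loc$. We claim nothing about invariant measures that are not of this form. Condition (SG), which we take from the preprint \cite{BDL}, serves only to remove the logarithm from the rate.
\end{remark}

\begin{remark}
The Holley--Stroock method compares the dynamics up to time $t$ with the dynamics on a torus of side $L\sim t$, which must then relax in a time much shorter than $L$. Here the comparison is exact, by finite speed of propagation. The relaxation meets three obstacles.

\smallskip\noindent(a) \emph{Entropy is dissipated only in the velocity.} Lu \cite{Lu} overcame this for convex potentials by differentiating a Wasserstein distance twice in time. Li and Lu developed this into a space-time logarithmic Sobolev inequality and hypercontractivity \cite{LL1}, and a kinetic evolution variational inequality for semiconvex potentials \cite{LL2}. The computation in Step 1 of Lemma \ref{L:ST} is theirs. Our potential is not semiconvex uniformly in the cutoff. We use Nelson's splitting \cite{Nel} to show that, for densities bounded by $e^h$, it behaves like a semiconvex potential with constant $C(\log h)^m$. The defect is then absorbed by a short run of the overdamped flow.

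\smallskip\noindent(b) \emph{The entropy may be infinite at all times.} After a cold start, the high modes have only $1-e^{-t}$ times their equilibrium variance. We couple the solution to a process that has a density, by a Girsanov shift of the low modes. This device goes back to \cite{EMS} and was used for the present equation in \cite{To2}.

\smallskip\noindent(c) \emph{Bounds polynomial in $t$ and $L$ are needed.} The pathwise bounds of \cite{GKOT,To1} are doubly exponential in time and limited to $k=4$. We follow instead the scheme of Forcella and Pocovnicu \cite{FP}: a variational bound on the Gibbs density in the manner of \cite{BG}, an expansion around the linear solution, and Bourgain's invariant measure argument \cite{Bou}. We apply it to a time-dependent family of Gibbs measures, with Jarzynski's identity \cite{Jar} in place of invariance. Part (i) of Theorem \ref{T:general} is a by-product.
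\end{remark}

\subsection{Organisation of the paper}
Section \ref{S:prelim} collects deterministic and Gaussian estimates, and Section \ref{S:gibbs} treats the truncated Gibbs measures. In Section \ref{S:relax} we prove that bounded densities relax quickly. Section \ref{S:apriori} contains the a priori bounds and the coupling. The theorems are proved in Section \ref{S:proof}. Two finite-dimensional facts are checked in Appendix \ref{S:app}.

\section{Preliminary deterministic and stochastic tools}\label{S:prelim}

Until Subsection \ref{SS:plane} we work on $\T_L^2$ with $L\ge16$. Fourier coefficients refer to an orthonormal basis. The constants $C,c$ never depend on $L$ or $N$, and $A,A_1,A_2,\dots$ are exponents depending only on $k$ and $\eps$. The values of $C$, $c$ and $A$ may change from line to line. We write
\[
X\lL Y\qquad\text{for}\qquad X\le CL^AY .
\]
By dilation, the usual embedding and product estimates hold on $\T_L^2$ in this sense. On every $\cH^a$ we have $\|S(t)\|\le Ce^{-t/2}$.

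The space $E_N:=\Pj_NL^2(\T_L^2;\R)$ carries the Euclidean norm $|\cdot|$ of $L^2$. Let $\mu^N$ be the image of $\mu_L$ in $E_N$, and let
\[
\rho^N:=Z_N^{-1}e^{-V_N}\mu^N\propto e^{-U(x)}dx,\qquad U(x):=\tfrac12\|x\|_{H^1}^2+V_N(x).
\]
The measures $\vec\mu^N$ and $\vec\rho^N$ are their products with the standard Gaussian measure on $E_N$. We write $\Ent(\pi|\rho)=\int\log\frac{d\pi}{d\rho}\,d\pi$ and $I(\pi|\rho)=\int|\nabla\log\frac{d\pi}{d\rho}|^2d\pi$. The quadratic Wasserstein distance is $W_2$, and $\|\nu-\nu'\|_\TV=\sup_E|\nu(E)-\nu'(E)|$.

\subsection{Deterministic estimates}
Let $r:=1-\frac1{2k}$. Then
\begin{equation}\label{gap}
H^r\subset W^{\eps,2k}\qquad\text{and}\qquad s-r-\eps\ge\tfrac1{4k}.
\end{equation}
For smooth $u$ and $c\in\R$, let $\Xi(u;c):=(H_j(u;c))_{1\le j\le k-1}$, viewed as an element of $\cZ:=\prod_{j=1}^{k-1}W^{-\eps,2k/j}$, and let
\[
[u]_c:=1+\sum_{j=1}^{k-1}\|H_j(u;c)\|_{W^{-\eps,2k/j}}^{1/j}.
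\]

\begin{lemma}\label{L:det}
For smooth $u,u',w$ and $c,c'\in\R$, we have
\begin{gather}
[u+w]_c\lL[u]_c+\|w\|_{H^r},\qquad \|P'(u;c)\|_{H^{-\eps}}\lL[u]_c^{k-1},\label{D1}\\
\|P'(u+w;c)-P'(u;c)\|_{H^{-\eps}}\lL([u]_c+\|w\|_{H^r})^{k-2}\|w\|_{H^r},\label{D2}\\
\|P'(u+w;c)-P'(u'+w;c')\|_{H^{-\eps}}\lL(1+\|w\|_{H^r})^k\|\Xi(u;c)-\Xi(u';c')\|_\cZ.\label{D3}
\end{gather}
\end{lemma}

\begin{proof}
For $1\le j\le k-2$, the dual form of the fractional Leibniz rule \cite{BOZ} and \eqref{gap} give
\[
\|fw\|_{W^{-\eps,2k/(j+1)}}\lL\|f\|_{W^{-\eps,2k/j}}\|w\|_{H^r}.
\]
Expand by \eqref{taylor} and apply this repeatedly. All the spaces $W^{-\eps,2k/j}$ embed in $H^{-\eps}$.
\end{proof}

\subsection{Regularity of stochastic objects}
For a centred Gaussian field $y$ we write $y_N=\Pj_Ny$ and $\wick{y_N^j}=H_j(y_N;\E y_N^2)$.

\begin{lemma}\label{L:gauss}
Let $y,y'$ be independent, centred, spatially homogeneous Gaussian fields with $\E|\widehat y(n)|^2\le C\jb n^{-2}$ and $\E|\widehat{y'}(n)|^2\le C\varsigma^2\jb n^{-2}$, where $\varsigma\le1$. Fix $0<\delta\le\frac14$. For $1\le j\le k$, $p\ge2$ and $N\ge M\ge1$, we have in $L^p(\Omega;W^{-\delta,\infty})$
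\[
\|\wick{y_N^j}\|\lL p^{\frac j2},\quad\|\wick{y_N^j}-\wick{y_M^j}\|\lL p^{\frac j2}M^{-\frac\delta4},\quad\|\wick{(y+y')_N^j}-\wick{y_N^j}\|\lL p^{\frac j2}\varsigma .
\]
Moreover,
\begin{equation}\label{VNM}
\|V_N-V_M\|_{L^p(\mu_L)}+\|\nabla(V_N-V_M)\|_{L^p(\mu_L;H^{-1})}\lL p^{\frac k2}M^{-\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
The hypotheses persist after dilation to the unit torus. Each of the three fields is homogeneous and lies in the $j$-th Wiener chaos. The variance of its $n$-th Fourier coefficient is $j!$ times a sum, over $n_1+\dots+n_j=n$, of products of $j$ variances of Fourier coefficients. In the second case some $|n_i|\gtrsim M$, and in the third case some factor comes from $y'$. These sums are bounded by $C\jb n^{-2+\delta}$ times $1$, $M^{-\delta/2}$ and $\varsigma^2$ respectively. The Wiener chaos estimate and Sobolev embedding give the three bounds, as in \cite[Section 2]{FP}.

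For $n=0$ the second sum is $O(M^{-1})$, which bounds $V_N-V_M$ in $L^2(\mu_L)$. A polynomial $X$ of degree at most $k$ satisfies $\int\|\nabla X\|_{H^{-1}}^2d\mu_L\le k\int X^2d\mu_L$. The Wiener chaos estimate now gives \eqref{VNM}.
\end{proof}

The next lemma says that $\vec\psi(t)$ is close to a free field at temperature $1-e^{-t}$.

\begin{lemma}\label{L:cold}
Let $\theta(t):=1-e^{-t}$ and $\beta:=\theta'/(2\theta)$.

\noindent{\rm(i)} The function $b_N:=\E\psi_N^2-\theta\sigma_N$ satisfies $|b_N(t)|\le C$ and $|b_N'(t)|\le C\theta'(t)(t+t^{-1})$.

\noindent{\rm(ii)} For $0<t\le1$ there are $\cF_t$-measurable centred Gaussian fields $(g^0,g^1)$ and $\vec y$ such that
\[
\vec\psi(t)=\sqrt{\theta(t)}\,(g^0,g^1+\beta(t)g^0)+\vec y,\qquad\Law(g^0,g^1)=\vec\mu_L,\qquad\E\|\vec y\|_{\cH^s}^2\lL t^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\omega_n=(\jb n^2-\frac14)^{1/2}$. In a real Fourier basis, the vectors $X_n=(\jb n\widehat\psi(t,n),\dt\widehat\psi(t,n))$ are independent. Each is the Wiener integral over $t'\in[0,t]$ of
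\[
\sqrt2\,e^{-t'/2}\Big(\tfrac{\jb n}{\omega_n}\sin\omega_nt',\ \cos\omega_nt'-\tfrac1{2\omega_n}\sin\omega_nt'\Big).
\]
Hence its covariance matrix $C_n$ is positive definite, and $C_n=\theta\,\mathrm{Id}+O(\jb n^{-1})$. This gives $|b_N|\le C$.

Define $(\jb n\widehat{g^0}(n),\widehat{g^1}(n)):=C_n^{-1/2}X_n$. Since $|C_n^{1/2}-\sqrt\theta\,\mathrm{Id}|\le C\theta^{-1/2}\jb n^{-1}$ and $\sqrt\theta\beta\le\theta^{-1/2}$, we obtain $\E\|\vec y\|_{\cH^s}^2\le C\theta^{-1}\sum_n\jb n^{2s-4}$. This proves (ii). Finally,
\[
b_N'(t)=e^{-t}L^{-2}\sum_{|n|\le N}\big(\omega_n^{-2}-\jb n^{-2}-\omega_n^{-2}\cos2t\omega_n\big).
\]
The first two terms together contribute $O(e^{-t})$. By Sierpi\'nski's bound in the circle problem \cite{Hux}, $L^{-2}\#\{n:\omega_n\le y\}=y^2/(4\pi)+O(y^{2/3})$ for $y\ge\frac12$. In the oscillating sum, the main term gives a multiple of $\int_{1/2}^Yy^{-1}\cos(2ty)\,dy=O(t^{-1})$, uniformly in $Y$. The error gives $O(1+t)$ after an integration by parts.
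\end{proof}

\subsection{The truncated equation}
Cold and thermal starts on $\T_L^2$ are defined as before, with $\Law(\vec g)=\vec\mu_L$ and $\vec w_0\in\cH^s(\T_L^2)$. To compare with the plane we allow a small shift of the Wick constant:
\[
c_N(t):=\E\psi_N(t)^2\quad\text{(cold)},\qquad c_N(t):=\sigma_N-b\quad\text{(thermal)},
\]
where $b$ is a constant with $|b|\le Ce^{-L/2}$. Let $u_N=z_N+w_N$ be the $E_N$-valued solution of
\begin{equation}\label{trunc}
\cL u_N+\Pj_NP'(u_N;c_N(t))=\sqrt2\,\Pj_N\xi
\end{equation}
with $\vec w_N(0)=\Pj_N\vec w_0$. It is global, because the energy is a Lyapunov function. For an interval $I$ we set
\[
\cN_I(u):=\Big(\int_I[u(t)]_{c(t)}^{2k}\,dt\Big)^{1/2k},
\]
where $c(t)$ is the Wick constant in the equation for $u$. By Lemma \ref{L:gauss},
\begin{equation}\label{zbound}
\big\|[z_N(t)]_{c_N(t)}\big\|_{L^p(\Omega)}\lL\sqrt p ,
\end{equation}
and $\Xi(z_N;c_N)$ converges almost surely in $L^{2k}_\loc(\R_+;\cZ)$. Its limit defines the equation \eqref{weq} on $\T_L^2$. The estimates of Lemma \ref{L:det} and a contraction argument give a unique maximal solution $\vec w\in C([0,T_{\max});\cH^s)$, whose norm is unbounded if $T_{\max}<\infty$. By the same estimates and Gronwall's lemma,
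\begin{equation}\label{conv}
\vec w_N\to\vec w\quad\text{in }C([0,T];\cH^s)\text{ for every }T<T_{\max},\text{ almost surely.}
\end{equation}

We use Girsanov's theorem in the following form. Let $\eta$ be progressively measurable, $E_N$-valued and zero before time $t_0$, with $\int|\eta|^2dt\le B$ surely. Then $\xi+\eta$ is a white noise under an equivalent measure $\QQ$ that agrees with $\PP$ on $\cF_{t_0}$. By the Cauchy--Schwarz and Pinsker inequalities, for every event $E$,
\begin{equation}\label{girs}
\PP(E)\le e^{B/2}\QQ(E)^{1/2},\qquad\|\PP-\QQ\|_\TV\le\sqrt B .
\end{equation}

\section{Estimates on the renormalized Gibbs measures}\label{S:gibbs}

\subsection{Exponential integrability}
We repeat the variational argument of \cite{BG} and \cite[Section 3]{FP}, keeping track of the coefficients and of the volume.

\begin{lemma}\label{L:exp}
Let $\Gamma\ge1$. Let $Q$ be a polynomial of degree $k$ whose coefficients are bounded by $\Gamma$ and whose leading coefficient is at least $\Gamma^{-1}$. Then, uniformly in $N$,
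\[
\log\int\exp\Big(-\int_{\T_L^2}Q(u;\sigma_N)\,dx\Big)d\mu^N(u)\lL\Gamma^{4k}.
\]
\end{lemma}

\begin{proof}
Let $Y$ have law $\mu^N$. By the Bou\'e--Dupuis formula (\cite{BoD}, in the form \cite[Lemmas 3.2 and 3.3(ii)]{FP}), the left-hand side is at most
\[
\sup_\Theta\E\Big[-\int Q(Y+\Theta;\sigma_N)\,dx-\tfrac12\|\Theta\|_{H^1}^2\Big],
\]
where $\Theta$ ranges over $E_N$-valued random variables. Let $X:=1+\|\Theta\|_{H^1}^2+\|\Theta\|_{L^k}^k$ and $\delta:=k^{-2}$. For $0\le j\le k-1$, Besov duality, interpolation and Sobolev embedding give
\[
\Big|\int f\Theta^jdx\Big|\lL\|f\|_{W^{-\delta,\infty}}\|\Theta^j\|_{L^1}^{1-\delta}\|\Theta^j\|_{W^{1,1}}^\delta\lL\|f\|_{W^{-\delta,\infty}}X^{\frac jk+\frac{j\delta}2}.
\]
The last exponent is at most $1-\frac1{2k}$. Let $\mathcal Y:=1+\sum_{j=1}^k\|\wick{Y^j}\|_{W^{-\delta,\infty}}$. By \eqref{taylor} and Young's inequality, the quantity under the expectation is at most
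\[
CL^A\Gamma\,\mathcal Y\,X^{1-\frac1{2k}}-\frac{X-1}{2\Gamma}\lL\Gamma^{4k}\mathcal Y^{2k}.
\]
Lemma \ref{L:gauss} concludes the proof.
\end{proof}

Together with Jensen's inequality, this shows that
\begin{equation}\label{dens}
|\log Z_N|+\log\big\|d\rho^N/d\mu^N\big\|_{L^2(\mu^N)}\lL1 .
\end{equation}
With \eqref{VNM}, it also shows that $e^{-V_N}\to e^{-V}$ in $L^p(\mu_L)$ for all $p<\infty$.

\subsection{Semiconvexity and the logarithmic Sobolev inequality}

\begin{lemma}\label{L:convex}
Let $h\ge L$ be large and $N\ge h^{A}$. There are a number $1\le\kappa\le C(\log h)^m$ and a function $\mathfrak r\ge0$ on $E_N$ such that, for all $x,y\in E_N$,
\begin{equation}\label{semi}
\langle\nabla U(x),y-x\rangle\le U(y)-U(x)+\tfrac\kappa2|x-y|^2+\mathfrak r(x)+\mathfrak r(y),
\end{equation}
and $\int\mathfrak r\,d\pi\le\frac12h^{-2}$ for every probability measure $\pi\le e^{3h}\rho^N$.
\end{lemma}

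\begin{proof}
For $2\le M\le N$, split $U=\frac12\|\cdot\|_{H^1}^2+V_M+(V_N-V_M)$. By homogeneity of the Hermite polynomials, $P''(\cdot\,;\sigma_M)\ge-C(1+\sigma_M)^m$. Hence $\nabla^2V_M\ge-\kappa$ with $\kappa=C(\log M)^m$. Set
\[
\mathfrak r:=|V_N-V_M|+\|\nabla(V_N-V_M)\|_{H^{-1}}^2 .
\]
The quadratic part of $U$ exceeds its tangent plane at $x$ by $\frac12\|y-x\|_{H^1}^2$. Also,
\[
\langle\nabla(V_N-V_M)(x),y-x\rangle\le\tfrac12\|\nabla(V_N-V_M)(x)\|_{H^{-1}}^2+\tfrac12\|y-x\|_{H^1}^2 .
\]
This proves \eqref{semi}. By \eqref{dens}, the density of $\pi$ with respect to $\mu^N$ has $L^2$ norm at most $e^p$, where $2\le p\le Ch^A$. By interpolation with $L^1$, its norm in $L^{p/(p-1)}$ is at most $e^2$. So \eqref{VNM} gives $\int\mathfrak r\,d\pi\lL p^kM^{-1/2}$. It remains to take for $M$ a large fixed power of $h$.
\end{proof}

Condition (LS) concerns $\rho_L$ and not $\rho^N$. The following substitute is enough, because $N$ will be sent to infinity first.

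\begin{lemma}\label{L:LSI}
Assume {\rm(LS)} and fix a large $L$. There is a sequence $\delta_N\to0$ such that every probability measure $\pi\le B\rho^N$ with a smooth positive density satisfies
\[
\Ent(\pi|\rho^N)\le\gamma^{-1}I(\pi|\rho^N)+B\delta_N .
\]
\end{lemma}

\begin{proof}
Let $\E_N$ be the conditional expectation given $\Pj_Nu$ under $\mu_L$. Write $a=e^{-V}$, $a_N=e^{-V_N}$ and $\bar a=\E_Na$. The image of $\rho_L$ in $E_N$ is $\bar\rho=Z^{-1}\bar a\mu^N$. Since $\E_NV=V_N$, Jensen's inequality gives $\bar a\ge a_N$. The derivatives of $a$ along $E_N$ lie in every $L^p(\mu_L)$, so $\bar a$ is smooth by Sobolev embedding.

Let $\Upsilon:=\log(a_N/\bar a)$. By (LS) and a standard cutoff argument,
\[
\Ent(\pi|\bar\rho)\le\frac1{2\gamma}I(\pi|\bar\rho)\le\frac1\gamma I(\pi|\rho^N)+\frac B\gamma\int|\nabla\Upsilon|^2d\rho^N .
\]
Since $\log x\le(x-1)_+$, we also have $\Ent(\pi|\rho^N)\le\Ent(\pi|\bar\rho)+B\|\bar\rho-\rho^N\|_\TV$, and the last norm tends to $0$.

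It remains to estimate $\nabla\Upsilon$. The vector $X:=\Pj_N\wick{P'(u)}-\nabla V_N$ satisfies $\E_NX=0$. Therefore
\[
\nabla\Upsilon=\bar a^{-1}\E_N[Xa]=\bar a^{-1}\E_N[X(a-a_N)].
\]
We use $|a-a_N|\le|V-V_N|(a+a_N)$, the Cauchy--Schwarz inequality and $a_N\le\bar a$. They give
\[
\int|\nabla\Upsilon|^2a_N\,d\mu_L\le2\int|X|^2|V-V_N|^2(a+a_N)\,d\mu_L .
\]
By Lemma \ref{L:gauss}, $|X|=O(N^{1/4})$ and $V-V_N=O(N^{-1/2})$ in every $L^p(\mu_L)$. So the right-hand side tends to $0$.
\end{proof}

\section{Relaxation of bounded densities}\label{S:relax}

In this section we consider \eqref{trunc} with $c_N=\sigma_N$. In the variables $(x,v)=\vec u_N$, its generator is
\[
v\cdot\nabla_x-\nabla U\cdot\nabla_v+\Delta_v-v\cdot\nabla_v ,
\]
and it preserves $\vec\rho^N$. Let $\cP_t$ be its semigroup. If the initial law is $f_0\vec\rho^N$, the law at time $t$ is $f_t\vec\rho^N$ with $f_t=\cP_t^*f_0$.

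\begin{proposition}\label{P:relax}
Assume {\rm(LS)}. Let $L$ be large, $h\ge L$ and $N\ge N_0(L,h)$. There is an integer $1\le T_*\le C(\log h)^{2m+1}$ such that every probability density $f_0\le e^{h/2}$ satisfies
\begin{align}
\|f_t\vec\rho^N-\vec\rho^N\|_\TV&\le2^{1-t/T_*}&&\text{for }0\le t\le h/2,\label{R1}\\
\int(f_t-e^y)_+\,d\vec\rho^N&\le e^{1-y}&&\text{for }t\ge T_*,\ 0\le y\le h.\label{R2}
\end{align}
\end{proposition}

We call a function on $E_N^2$ \emph{regular} if it is smooth, positive, and constant outside a compact set. Fix an integer $T\ge1$ and regular functions $f_0,g_T\le e^{h+1}$ with $\int f_0\,d\vec\rho^N=\int f_Tg_T\,d\vec\rho^N=1$. For $0\le t\le T$, let $g_t:=\cP_{T-t}g_T$. Then $p_t:=f_tg_t\vec\rho^N$ is a probability measure, and we set
\[
\sH(t):=\Ent(p_t|\vec\rho^N),\qquad\sa(t):=\int\big(|\nabla_v\log f_t|^2+|\nabla_v\log g_t|^2\big)\,dp_t .
\]
The functions $f_t$ and $g_t$ are bounded above and away from zero. Lemma \ref{L:reg} justifies the differentiations and integrations by parts applied to them below.

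\begin{lemma}\label{L:ST}
Under the assumptions of Proposition \ref{P:relax}, every closed unit interval $J\subset[0,T]$ satisfies
\[
\min_J\sH\le\Lambda\int_J\sa\,dt+\frac1h,\qquad\text{where }\Lambda:=C(\log h)^{2m}.
\]
\end{lemma}

\begin{proof}
We identify measures with their Lebesgue densities. Let $q_t$ be the $x$-marginal of $p_t$, so that $q_t\le e^{3h}\rho^N$. Let $\bar v(t,x)$ and $\Sigma(t,x)$ be the conditional mean and covariance of $v$ given $x$. They are smooth and bounded.

Write $\sH=\sH_x+\sH_v$, where $\sH_x=\Ent(q_t|\rho^N)$. The Gaussian logarithmic Sobolev inequality in $v$ gives $\sH_v\le\sa$. Among laws with a given mean and covariance, the Gaussian one has the least entropy relative to the standard Gaussian measure. Hence
\begin{equation}\label{Hv}
\int\big(|\bar v|^2+\tr\Sigma-\dim E_N-\log\det\Sigma\big)\,dq_t\le2\sH_v\le2\sa .
\end{equation}
In particular $\int|\bar v|^2dq_t\le2\sa$.

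The equations for $f$ and $g$ combine to
\[
\dt p+v\cdot\nabla_xp+\dv_v\big((\omega-\nabla U)p\big)=0,\qquad\omega:=\nabla_v\log(g/f).
\]
Let $\bar\omega$ be the conditional mean of $\omega$ given $x$, so that $\int|\bar\omega|^2dq_t\le2\sa$. Integrating against $1$ and $v$, we find
\begin{equation}\label{euler}
\dt q+\dv(q\bar v)=0,\qquad\dt\bar v+\bar v\cdot\nabla\bar v=\bar\omega-\nabla U-q^{-1}\dv(q\Sigma).
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 1. A second order inequality.}
Let $\pi\le e^{3h}\rho^N$ be a probability measure, and let $D(t):=\frac12W_2^2(q_t,\pi)$. We claim that, in the sense of distributions on $(0,T)$,
\begin{equation}\label{EVI}
D''\le4\sa+(\kappa+1)D+\Ent(\pi|\rho^N)-\sH+h^{-2}.
\end{equation}

Fix $t$. By Brenier's theorem, the optimal map from $q_t$ to $\pi$ is the gradient of a convex function $\Psi$. By McCann's theorem, its Alexandrov Hessian $G$ satisfies $q_t=\pi(\nabla\Psi)\det G$ almost everywhere. See \cite[Theorems 2.12 and 4.8]{Vil}. Taking logarithms and integrating, we get
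\begin{equation}\label{MA}
\int\big(U(\nabla\Psi)-U\big)\,dq_t=\Ent(\pi|\rho^N)-\sH_x+\int\log\det G\,dq_t .
\end{equation}

Let $X_{t'}$ be the flow of $\bar v$ with $X_t=\mathrm{id}$. It transports $q_t$ to $q_{t'}$. Therefore
\[
\widetilde D(t'):=\tfrac12\int|X_{t'}-\nabla\Psi|^2dq_t\ge D(t'),
\]
with equality at $t'=t$. The displacement $X_{t'}(x)-x$ is bounded, and the acceleration in \eqref{euler} is $O(e^{\delta U})$ for every $\delta>0$. Thus $\widetilde D$ is of class $C^2$. With $\Theta:=x-\nabla\Psi(x)$,
\[
\widetilde D''(t)=\int\big(|\bar v|^2+\langle\bar\omega,\Theta\rangle-\langle\nabla U,\Theta\rangle\big)\,dq_t-\int\langle\dv(q_t\Sigma),\Theta\rangle\,dx .
\]

The distributional Hessian of $\Psi$ is a measure that dominates $G\,dx$. We integrate the last term by parts against cutoffs increasing to $1$, and find that it is at most $\int(\tr\Sigma-\tr(\Sigma G))\,dq_t$. Next, $\int\langle\bar\omega,\Theta\rangle dq_t\le\sa+D$. By Lemma \ref{L:convex} and \eqref{MA},
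\[
-\int\langle\nabla U,\Theta\rangle\,dq_t\le\Ent(\pi|\rho^N)-\sH_x+\int\log\det G\,dq_t+\kappa D+h^{-2}.
\]
The inequality $\log x\le x-1$, applied to the eigenvalues of $\Sigma G$, gives
\[
\log\det G-\tr(\Sigma G)\le-\dim E_N-\log\det\Sigma .
\]
By \eqref{Hv}, $\widetilde D''(t)$ is therefore at most the right-hand side of \eqref{EVI}. So the upper second symmetric derivative of the continuous function $D$ is everywhere bounded by that right-hand side, which is continuous in $t$. This implies \eqref{EVI}.

\smallskip\noindent$\bullet$ {\bf Step 2. Choice of $\pi$.}
Let $t_1$ minimize $\sH$ on $J$, and put $\mathsf A:=\int_J\sa\,dt$. The continuity equation gives $W_2^2(q_t,q_{t_1})\le2\mathsf A$ on $J$. Hence $D(t)\le W_2^2(q_{t_1},\pi)+2\mathsf A$ there. We test \eqref{EVI} against a fixed non-negative bump function of integral $1$ supported in the interior of $J$. With $\kappa_1:=\kappa+C$, we obtain
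\begin{equation}\label{crit}
\sH(t_1)\le\Ent(\pi|\rho^N)+\kappa_1W_2^2(q_{t_1},\pi)+C\kappa_1\mathsf A+h^{-2}.
\end{equation}

Let $\pi_\tau$ be the law at time $\tau$ of the diffusion with generator $\Delta-\nabla U\cdot\nabla$ and initial law $q_{t_1}$. Then $\pi_\tau\le e^{3h}\rho^N$. The entropy identity and the bound on the Wasserstein speed of this flow \cite{OV} read
\[
\mathsf D:=\sH_x(t_1)-\Ent(\pi_\tau|\rho^N)=\int_0^\tau I(\pi_{\tau'}|\rho^N)\,d\tau',\qquad W_2^2(q_{t_1},\pi_\tau)\le\tau\mathsf D .
\]
We take $\tau=1/(2\kappa_1)$ and $\pi=\pi_\tau$ in \eqref{crit}. This gives
\[
\sH_v(t_1)+\tfrac12\mathsf D\le C\kappa_1\mathsf A+h^{-2}.
\]
The entropy decreases along the flow, so Lemma \ref{L:LSI}, averaged over $[0,\tau]$, yields $\Ent(\pi_\tau|\rho^N)\le2\kappa_1\gamma^{-1}\mathsf D+e^{3h}\delta_N$. Altogether,
\[
\sH(t_1)=\sH_v(t_1)+\mathsf D+\Ent(\pi_\tau|\rho^N)\le C\kappa_1^2\mathsf A+C\kappa_1h^{-2}+e^{3h}\delta_N .
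\]
This proves the lemma, since $h$ is large and $N\ge N_0(L,h)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:relax}]
In the setting of Lemma \ref{L:ST}, let $\sF(t):=\int\log f_t\,dp_t$ and $\sG(t):=\int\log g_t\,dp_t$. Then $\sH=\sF+\sG$, and
\[
\sF'=-\int|\nabla_v\log f_t|^2dp_t,\qquad\sG'=\int|\nabla_v\log g_t|^2dp_t .
\]
Also $\sG=\Ent(p_t|f_t\vec\rho^N)\ge0$. Lemma \ref{L:ST} on $[j,j+1]$ therefore gives
\[
\sF(j+1)\le\Lambda\big(\sF(j)-\sF(j+1)+\sG(j+1)-\sG(j)\big)+h^{-1}.
\]
We iterate, using that $\sG$ is non-decreasing and $\sF(0)\le h+1$, and obtain
\[
\sF(T)\le\Big(\frac\Lambda{1+\Lambda}\Big)^T(h+1)+\sG(T)+h^{-1}.
\]
With $T=T_*:=\lceil C\Lambda\log h\rceil$, this becomes
\begin{equation}\label{hyper}
\int g_T(\log f_T)f_T\,d\vec\rho^N\le\int g_T(\log g_T)f_T\,d\vec\rho^N+\frac2h .
\end{equation}
By dominated convergence, \eqref{hyper} extends to all measurable $0\le g_T\le e^h$ with $\int g_Tf_T\,d\vec\rho^N=1$.

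Let $E=\{f_T>e^y\}$ and $\varpi=\int_Ef_T\,d\vec\rho^N$. If $\varpi\ge e^{-h}$, the choice $g_T=\varpi^{-1}\mathbf 1_E$ gives $y\le1-\log\varpi$. So $\varpi\le e^{1-y}$ in all cases, which proves \eqref{R2} at $t=T_*$. The choice $g_T=1$ and Pinsker's inequality give
\begin{equation}\label{quarter}
\|f_{T_*}\vec\rho^N-\vec\rho^N\|_\TV\le\tfrac14 .
\end{equation}
By approximation in $L^1$, both conclusions hold for every probability density $f_0\le e^h$. The left-hand side of \eqref{R2} is non-increasing in $t$ by Jensen's inequality, so \eqref{R2} is proved.

Finally, let $f_0,f_0'\le B\le e^h$ be probability densities. By \eqref{quarter}, $\min(f_{T_*},f'_{T_*})$ has mass at least $\frac12$. Removing a common part of mass $\frac12$, we write $f_{T_*}-f'_{T_*}$ as half the difference of two probability densities bounded by $2B$. Starting from $B=e^{h/2}$ and $f_0'=1$, this step can be repeated $\lfloor h/2\rfloor$ times. This gives \eqref{R1}.
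\end{proof}

\section{First order expansion and a priori bounds}\label{S:apriori}

In this section we prove the following bound. It does not use (LS).

\begin{proposition}\label{P:apriori}
Consider a cold or a thermal start on $\T_L^2$. If $R\ge L$ is large and $\|\vec w_0\|_{\cH^s}\le R$ almost surely, then for all $N$
\[
\PP\Big(\sup_{0\le t\le R}\|\vec w_N(t)\|_{\cH^s}>R^A\Big)\le3e^{-R}.
\]
Consequently, for every $\cF_0$-measurable $\vec w_0\in\cH^s$, we have $T_{\max}=\infty$ almost surely.
\end{proposition}

We first treat one Gaussian initial datum. We then transfer the bound by a coupling.

\subsection{A reference solution}
For a cold start, $\theta$, $\beta$ and $b_N$ are as in Lemma \ref{L:cold}. For a thermal start we set $\theta=1$, $\beta=0$ and $b_N=-b$. In both cases $c_N=\theta\sigma_N+b_N$.

\begin{lemma}\label{L:ref}
Let $\Gamma\ge L$. Let $t_0\in[\Gamma^{-1},1]$ for a cold start, and $t_0=0$ for a thermal start. Let $\bar u$ solve \eqref{trunc} for $t\ge t_0$ with datum $\sqrt{\theta(t_0)}\,\Pj_N(g^0,g^1+\beta(t_0)g^0)$, where $(g^0,g^1)$ is $\cF_{t_0}$-measurable with law $\vec\mu_L$. Then
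\[
\big\|[\bar u(t)]_{c_N(t)}\big\|_{L^p(\Omega)}\le C\Gamma^Ap^{k/2}\qquad\text{for }t_0\le t\le\Gamma,\ p\ge2 .
\]
\end{lemma}

\begin{proof}
Let $\phi:=\theta^{-1/2}\bar u$, so that $\vec\phi(t_0)$ has law $\vec\mu^N$. We have $1+2\beta=\theta^{-1}$ and $\beta'+\beta^2+\beta=-\beta^2$. A direct computation gives
\begin{equation}\label{phi}
\dt^2\phi+\theta^{-1}\dt\phi+(1-\Delta)\phi+\nabla\cV_t(\phi)=\sqrt{2/\theta}\;\Pj_N\xi,
\end{equation}
where
\[
\cV_t(\phi):=\int P_t(\phi;\sigma_N)\,dx,\qquad P_t(x):=\theta^{-1}P(\sqrt\theta\,x;b_N)-\tfrac12\beta^2x^2 .
\]
If the time is frozen in its coefficients, \eqref{phi} is a Langevin equation that preserves $e^{-\cV_t}\vec\mu^N$. Set
\[
\cW_t:=\cV_{t_0}(\phi(t_0))+\int_{t_0}^t(\partial_{t'}\cV_{t'})(\phi(t'))\,dt' .
\]
By Lemma \ref{L:jar}, for all measurable $\cO\ge0$,
\begin{equation}\label{jar}
\E\big[e^{-\cW_t}\cO(\vec\phi(t))\big]\le\int\cO\,e^{-\cV_t}d\vec\mu^N .
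\end{equation}
We will use that $\E e^X\le e^B$, with $B\ge1$, implies $\|X_+\|_{L^p}\le C(B+p)$. We claim that
\begin{equation}\label{work}
\|(\cW_t)_+\|_{L^p(\Omega)}\le C\Gamma^Ap^{k/2}.
\end{equation}
The coefficients of $P_t$ are $O(\Gamma^2)$, so \eqref{work} holds at $t=t_0$ by Lemma \ref{L:gauss}. For a thermal start $\cW_t$ is constant, and the claim is proved.

For a cold start, define $Q_t$ by
\[
\dt P_t=(m+1)\frac{\theta'}\theta(P_t-Q_t).
\]
The leading coefficient of $P_t$ is $a_k\theta^m$. So that of $Q_t$ is $a_k\theta^m/(m+1)\ge c\Gamma^{-m}$. By Lemma \ref{L:cold}(i), all coefficients of $Q_t$ are $O(\Gamma^2)$. Put
\[
X_t:=\cV_t(\phi(t))-\int Q_t(\phi(t);\sigma_N)\,dx-\cW_t .
\]
By \eqref{jar} and Lemma \ref{L:exp}, $\E e^{X_t}\le\exp(C\Gamma^A)$. On the other hand $\cW_t'=(m+1)\frac{\theta'}\theta(\cW_t+X_t)$, that is,
\[
(\theta^{-m-1}\cW_t)'=(m+1)\theta'\theta^{-m-2}X_t .
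\]
The factor in front of $X_t$ is positive, and its integral over $[t_0,\infty)$ is at most $\theta(t_0)^{-m-1}\le C\Gamma^{m+1}$. Minkowski's inequality gives \eqref{work}.

Now take $\cO=\exp([\phi]_{\sigma_N})$ in \eqref{jar}. By Lemmas \ref{L:gauss} and \ref{L:exp} and the Cauchy--Schwarz inequality,
\[
\E\exp\big([\phi(t)]_{\sigma_N}-\cW_t\big)\le\exp(C\Gamma^A).
\]
With \eqref{work}, this bounds $[\phi(t)]_{\sigma_N}$ in $L^p$ as required. Since $\theta\le1$ and $|b_N|\le C$, we have $[\bar u]_{c_N}\lL[\phi]_{\sigma_N}$.
\end{proof}

\subsection{A coupling}\label{SS:coupling}
Let $F(u):=\Pj_NP'(u;c(t))$ for a continuous function $c$. Let $u$ be an $E_N$-valued solution of
\[
\cL u+F(u)=\sqrt2\,\Pj_N\xi+\cE,\qquad t\ge t_0,
\]
where $\cE$ is continuous and adapted. Let $\vec d_0\in E_N^2$ be $\cF_{t_0}$-measurable, let $0<\tau\le1$, let $K\ge CL^A$ with $C$ and $A$ large, and put
\[
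M:=K^{12k^2}.
\]
Fix a smooth function $\chi$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. We define $\bar u:=u-d$ with $d=d_1+d_2$. Here $d_1$ is $\chi((t-t_0)/\tau)$ times the first component of $S(t-t_0)\Pj_M\vec d_0$, and $d_2$ is the maximal solution of
\[
\cL d_2=(1-\Pj_M)\cR,\qquad\vec d_2(t_0)=(1-\Pj_M)\vec d_0,\qquad\cR:=\cE+F(u-d)-F(u).
\]
Then $\bar u$ has datum $\vec u(t_0)-\vec d_0$, and
\begin{equation}\label{ubar}
\cL\bar u+F(\bar u)=\sqrt2\,(\Pj_N\xi+\eta),\qquad\sqrt2\,\eta:=\Pj_M\cR-\cL d_1 .
\end{equation}
To \emph{stop the coupling} at a stopping time $t_1$ means to set $\eta=0$ after $t_1$ and to continue $\bar u$ by \eqref{ubar}.

\begin{lemma}\label{L:couple}
Suppose that $d$ is defined on $I=[t_0,t_1]$, that $|I|\le K$, and that
\[
\|\vec d_0\|_{\cH^s}\le K,\qquad\|e^{(t-t_0)/8}\cE\|_{L^2(I;H^{-\eps})}\le M^{-1},\qquad\min\big(\cN_I(u),\cN_I(\bar u)\big)\le K .
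\]
Then, for $t\in I$,
\begin{gather}
\|\vec d_2(t)\|_{\cH^r}\le e^{-(t-t_0)/8},\label{C1}\\
\int_t^{t_1}|\eta|^2dt'\le e^{-(t-t_0)/4}\qquad\text{if }t\ge t_0+\tau,\label{C2}\\
\int_I|\eta|^2dt'\lL K^{\frac1{4k}}\tau^{-3}\big(1+\|\vec d_0\|_{\cH^s}+\cN_{I\cap[t_0,t_0+\tau]}(u)\big)^{2k}.\label{C3}
\end{gather}
In particular, $d$ does not blow up while the hypotheses hold.
\end{lemma}

\begin{proof}
Let $X:=\sup_Ie^{(t-t_0)/8}\|\vec d_2(t)\|_{\cH^r}$. By a continuity argument we may assume $X\le1$, provided that we improve this bound. Then $e^{(t-t_0)/8}\|d(t)\|_{H^r}\le CK$. We apply \eqref{D2} around $u$ or around $\bar u$, and use H\"older's inequality in time. Since $K\ge CL^A$,
\[
\|\cR-\cE\|_{H^{-\eps}}\le\mathsf l(t)\|d(t)\|_{H^r},\qquad\|\mathsf l\|_{L^2(I)}\le CL^AK^{k-\frac32}\le K^{k-1}.
\]
By \eqref{gap}, $M^{r-s}\le M^{-\eps}K^{-3k}$. Duhamel's formula then gives
\[
X\le CM^{r-s}\big(K+M^{-1}+K^k\big)\le CM^{-\eps}K^{-2k}<1,
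\]
which proves \eqref{C1}. After time $t_0+\tau$ we have $d=d_2$. Hence
\[
\|e^{(t-t_0)/8}\eta\|_{L^2([t_0+\tau,t_1];L^2)}\le CM^\eps\big(M^{-1}+K^{k-1}X\big)\le1,
\]
which proves \eqref{C2}. Before time $t_0+\tau$ we use
\[
|\cL d_1|\le C\tau^{-2}M^\eps\|\vec d_0\|_{\cH^s},\qquad|\Pj_M(\cR-\cE)|\lL M^\eps\big([u]_c+\|\vec d_0\|_{\cH^s}\big)^{k-1}.
\]
Our choice of $\eps$ gives $M^{2\eps}\le K^{1/(4k)}$, and \eqref{C3} follows.
\end{proof}

\subsection{Proof of Proposition \ref{P:apriori}}
The cost \eqref{C3} is a smaller power of $K$ than the exponent in the tail bound for the reference solution. The tail bound therefore survives the change of measure.

\smallskip\noindent$\bullet$ {\bf Step 1. The initial layer.}
By \eqref{zbound} and Chebyshev's inequality, $\cN_{[0,1]}(z_N)\le R^{A_1}$ outside an event of probability $e^{-R}$. In that case Duhamel's formula and \eqref{D1} give, for $t\le1$,
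\[
\|\vec w_N(t)\|_{\cH^s}\le CR+CL^A\Big(t^{1/2}R^{kA_1}+t\sup_{[0,t]}\|\vec w_N\|_{\cH^s}^{k-1}\Big).
\]
So $\|\vec w_N\|_{\cH^s}\le2CR$ on $[0,2\tau]$, where $\tau:=R^{-A_2}$ and $A_2$ is large.

For a thermal start, let $t_0=0$ and $\vec d_0=\Pj_N\vec w_0$. For a cold start, let $t_0=\tau$ and $\vec d_0=\vec w_N(\tau)+\Pj_N\vec y$, with $\vec y$ given by Lemma \ref{L:cold}(ii) at time $\tau$. In both cases $\vec u_N(t_0)-\vec d_0$ is a datum as in Lemma \ref{L:ref}. Outside an event of probability $2e^{-R}$,
\begin{equation}\label{layer}
\|\vec d_0\|_{\cH^s}+\cN_{[0,2\tau]}(u_N)\le R^{A_3}.
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 2. The change of measure.}
Let $K:=R^{A_4}$, with $A_4$ large compared with the previous exponents. We apply the coupling to $u=u_N$, with $c=c_N$ and $\cE=0$. If $\|\vec d_0\|_{\cH^s}>K$, we stop it at $t_1=t_0$. Otherwise we stop it at the first time $t_1$ such that
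\[
t_1=R,\qquad\text{or}\qquad\cN_{[t_0,t_1]}(\bar u)=K,\qquad\text{or}\qquad\int_{t_0}^{t_1}|\eta|^2dt=K^{\frac1{2k}}.
\]
Under the measure $\QQ$ of \eqref{girs}, $\bar u$ is a reference solution. We use Lemma \ref{L:ref} with $\Gamma=R^{A_2}$ and Chebyshev's inequality with $p=K^{1/k}$. They give
\[
\QQ\big(\cN_{[t_0,R]}(\bar u)\ge K\big)\le\big(CR^AK^{-1/2}\big)^p\le\exp(-K^{1/k}).
\]
By \eqref{girs}, the same event has $\PP$-probability at most $\exp(\frac12K^{1/(2k)}-\frac12K^{1/k})\le e^{-R}$.

Suppose that this event does not occur and that \eqref{layer} holds. By \eqref{C3}, $\int|\eta|^2dt\le CR^AK^{1/(4k)}<K^{1/(2k)}$. Hence $t_1=R$. Now \eqref{D1} and \eqref{C1} give $\cN_{[0,R]}(u_N)\le K^2$, and Duhamel's formula gives $\sup_{[0,R]}\|\vec w_N\|_{\cH^s}\lL R+K^{2k}$. This is the required bound.

If $T_{\max}\le R$, then \eqref{conv} shows that $\sup_{[0,R]}\|\vec w_N\|_{\cH^s}>R^A$ for all large $N$. By Fatou's lemma, $\PP(T_{\max}\le R)\le3e^{-R}$. For general $\vec w_0$, we apply this to $\vec w_0\mathbf 1_{\{\|\vec w_0\|_{\cH^s}\le R\}}$ and let $R\to\infty$.\qed

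\section{Convergence to equilibrium}\label{S:proof}

Let $\Omega(t):=t/(\log t)^{2m+1}$ if only (LS) is assumed, and $\Omega(t):=t$ if (SG) is assumed as well.

\subsection{Large tori}

\begin{proposition}\label{P:torus}
Assume {\rm(LS)} and fix $\alpha\ge2$. Let $t$ be large and $8t\le L\le16t$. Consider a cold or a thermal start on $\T_L^2$ with $\|\vec w_0\|_{\cH^s}\le t^\alpha$ almost surely. Then every $1$-Lipschitz function $\cO$ on $\cH^{-\eps}(\T_L^2)$ with $|\cO|\le1$ satisfies
\[
|\E\,\cO(\vec u(t))-\vec\rho_L(\cO)|\le Ce^{-c\,\Omega(t)},
\]
where $C$ and $c$ may depend on $\alpha$.
\end{proposition}

\begin{proof}
Write $t=4T$ and $R=t^\alpha$. The parameters $K$, $M$ and $h$ below are fixed powers of $t$.

\smallskip\noindent$\bullet$ {\bf Step 1. A stationary linear part.}
After enlarging $\cF_0$, let $\vec g\,'$ have law $\vec\mu_L$ and be independent of all other data. Let $\vec z\,':=S(\cdot)\vec g\,'+\vec\psi$. This process is stationary with law $\vec\mu_L$. The function $u':=z_N'+w_N$ solves
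\[
\cL u'+\Pj_NP'(u';\sigma_N)=\sqrt2\,\Pj_N\xi+\cE,\qquad\cE:=\Pj_N\big(P'(z_N'+w_N;\sigma_N)-P'(z_N+w_N;c_N)\big).
\]
We compare both $z$ and $z'$ with $\psi$ by Lemma \ref{L:gauss}. Since $|b|\le Ce^{-L/2}$, we obtain for $t'\le4T$
\[
\E\big\|\Xi(z_N'(t');\sigma_N)-\Xi(z_N(t');c_N(t'))\big\|_\cZ^2\lL e^{-t'}.
\]
We combine this with \eqref{D1}, \eqref{D3}, \eqref{zbound} and Proposition \ref{P:apriori}. Let $K:=R^A$ with $A$ large, and $M=K^{12k^2}$. Outside an event of probability $Ce^{-cT}$,
\begin{equation}\label{good}
\|\vec w_N(T)\|_{\cH^s}<K,\qquad\cN_{[T,4T]}(u')<K,\qquad\|e^{(t'-T)/8}\cE\|_{L^2([T,4T];H^{-\eps})}<M^{-1}.
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 2. A process with a bounded density.}
We apply the coupling to $u'$, with $c=\sigma_N$, $t_0=T$, $\tau=1$ and $\vec d_0=\vec w_N(T)$. Then $\bar u$ has datum $\vec z_N{}'(T)$, whose law is $\vec\mu^N$. If $\|\vec d_0\|_{\cH^s}>K$, we stop at once. Otherwise we stop at time $4T$, or earlier if one of the last two norms in \eqref{good}, computed up to the current time, reaches its bound. By Lemma \ref{L:couple}, we have surely
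\begin{equation}\label{costs}
\int_T^{4T}|\eta|^2dt'\le K^{2k+1},\qquad\int_{2T}^{4T}|\eta|^2dt'\le e^{-T/4}.
\end{equation}
On the event \eqref{good}, $\vec u_N(4T)-\vec{\bar u}(4T)=\vec d_2(4T)+\Pj_N(\vec z-\vec z\,')(4T)$. By \eqref{C1} and the decay of $S$,
\begin{equation}\label{close}
\E\big|\cO(\vec u_N(4T))-\cO(\vec{\bar u}(4T))\big|\le Ce^{-cT}.
\end{equation}

Let $\nu$ be the law of $\vec{\bar u}(2T)$. By Girsanov's theorem it has a density $f$ with respect to $\vec\rho^N$. On $\{V_N\le K\}$ we have $d\vec\mu^N/d\vec\rho^N\le e^{2K}$ by \eqref{dens}, and $\mu^N(V_N>K)\le e^{-R}$ by Lemma \ref{L:gauss}. So \eqref{girs}, \eqref{costs} and the invariance of $\vec\rho^N$ give, for every Borel set $E$,
\[
\nu(E)\le e^{-R}+\exp(K^{2k+1})\,\vec\rho^N(E)^{1/2}.
\]
Take $h:=K^{2k+2}$ and $E=\{f>e^{h/4}\}$. Then $\vec\rho^N(E)\le e^{-h/4}$, and so $\nu(E)\le2e^{-R}$. Conditioning $\nu$ on the complement of $E$, we obtain a probability density $f_0\le e^{h/2}$ with $\|\nu-f_0\vec\rho^N\|_\TV\le2e^{-R}$.

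We apply \eqref{girs} once more, to the part of $\eta$ in $[2T,4T]$. With \eqref{costs} and \eqref{close}, this yields
\begin{equation}\label{red}
\Big|\E\,\cO(\vec u_N(t))-\int\cO f_{2T}\,d\vec\rho^N\Big|\le Ce^{-cT}.
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 3. Relaxation.}
Let $N\ge N_0(L,h)$. We have $T_*\le C(\log t)^{2m+1}$. By \eqref{R1}, the integral in \eqref{red} is within $2^{2-2T/T_*}$ of $\vec\rho^N(\cO)$. As $N\to\infty$, $\vec\rho^N(\cO)\to\vec\rho_L(\cO)$, and $\vec u_N(t)\to\vec u(t)$ almost surely in $\cH^{-\eps}$ by \eqref{conv}. This proves the proposition under (LS).

Assume now (SG), and use \eqref{R2} at time $T\ge T_*$ with $y=\lambda_0T/2$. We get
\begin{align*}
\Big|\int\cO f_{2T}\,d\vec\rho^N-\vec\rho_L(\cO)\Big|&=\Big|\int\big(\cP_T\cO-\vec\rho_L(\cO)\big)f_T\,d\vec\rho^N\Big|\\
&\le2e^{1-y}+e^y\|\cP_T\cO-\vec\rho_L(\cO)\|_{L^1(\vec\rho^N)}.
\end{align*}
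We apply \eqref{conv} to the thermal start with $b=0$ and $\vec w_0=0$, which is the dynamics that defines $\cP^L_T$. It shows that $(\cP_T\cO)\circ\Pj_N\to\cP_T^L\cO$ almost everywhere for $\vec\mu_L$. Since $e^{-V_N}\to e^{-V}$ in $L^1(\mu_L)$, the last norm converges to $\|\cP_T^L\cO-\vec\rho_L(\cO)\|_{L^1(\vec\rho_L)}$. By (SG) this is at most $Ce^{-\lambda_0T}$.
\end{proof}

\subsection{Proof of Theorems \ref{T:general} and \ref{T:main}}\label{SS:plane}
Fix $t\ge2$ and $L\ge8t$, and consider the cone $\mathcal C:=\{(t',x):0\le t'\le t,\ |x|<2t-t'\}$. Finite speed of propagation gives
\[
\|S(t')\vec f\|_{\cH^s(B_{\ell-t'})}\le C\|\vec f\|_{\cH^s(B_\ell)}.
\]
The product estimates of Lemma \ref{L:det} pass to restriction norms. By Gronwall's lemma, two functions in $C([0,t];\cH^s_\loc)$ that solve \eqref{weq} in $\mathcal C$ therefore agree in $\mathcal C$. This localization is the one used in \cite{To1,OTWZ}.

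Let $\xi^L,\zeta_0^L,\zeta_1^L$ be the periodic extensions of the restrictions of $\xi,\zeta_0,\zeta_1$ to $[-\frac L2,\frac L2)^2$. They define $\psi^L$, $\vec g^L$ and $z^L$ on $\T_L^2$, and $\psi^L=\psi$ in $\mathcal C$. Let $\chi_t$ be a dilate of a fixed smooth cutoff, equal to $1$ on $B_{2t}$ and supported in $B_{3t}$.

For a cold start put $\vec\varrho=0$. The Wick powers of $z$ and $z^L$ then agree in $\mathcal C$.

For a thermal start put $\vec\varrho:=\chi_t(\vec g-\vec g^L)$. The kernel $e^{-|x|}/(2\pi|x|)$ of $\jb\nabla^{-1}$ is smooth away from $0$ and decays exponentially. So $\vec\varrho$ is a smooth Gaussian field with $\E\|\vec\varrho\|_{\cH^s}^2\le C$. In $\mathcal C$ we have $\vec z=\vec z^L+S(\cdot)\vec\varrho$. Let $G_0$ be the Green function of $1-\Delta$ on $\R^2$. The variance of a mollification of $z^L$ exceeds that of $z$ by a quantity that tends to
\[
b:=\sum_{j\in\Z^2\setminus\{0\}}G_0(Lj)=O(e^{-L/2}).
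\]
We use this value of $b$ on the torus.

In both cases, let $u^L=z^L+w^L$ be the solution on $\T_L^2$ with $\vec w^L(0)=\chi_t\vec w_0+\vec\varrho$. It is global by Proposition \ref{P:apriori}. By \eqref{taylor}, the first component of $\vec w^L-S(\cdot)\vec\varrho$ solves \eqref{weq} in $\mathcal C$. These solutions are consistent as $t$ runs through the integers, by uniqueness in cones. This proves part (i) of Theorem \ref{T:general}, and it shows that
\[
\vec u(t)=\vec u^L(t)\qquad\text{in }B_t .
\]

Now assume (LS), and let $t$ be large and $8t\le L\le16t$. We have $\|\vec w^L(0)\|_{\cH^s}\le t^{\alpha+A}$ outside an $\cF_0$-measurable event of probability at most $\PP(\|\vec w_0\|_{\cH^s(B_{3t})}>t^\alpha)+Ce^{-t}$. On that event we replace $\vec w^L(0)$ by $0$. The restriction map from $\cH^{-\eps}(\T_L^2)$ to $\cH^{-\eps}(B_t)$ has norm at most $CL^A$. So Proposition \ref{P:torus} gives
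\begin{equation}\label{final}
\dist_t\big(\Law(\vec u(t)),\vec\rho_L\big)\le\PP\big(\|\vec w_0\|_{\cH^s(B_{3t})}>t^\alpha\big)+Ce^{-c\,\Omega(t)}.
\end{equation}

We apply \eqref{final} to the cold start with $\vec w_0=0$, at time $L/8$, on the tori of sides $L$ and $2L$. We obtain
\[
\dist_{L/8}(\vec\rho_L,\vec\rho_{2L})\le Ce^{-c\,\Omega(L/8)}.
\]
The distance $\dist_\ell$ increases with $\ell$. It is a complete metric for weak convergence of laws on $\cH^{-\eps}(B_\ell)$. Hence $\vec\rho_L$ converges to a law $\vec\rho_\infty$ on $\cH^{-\eps}_\loc(\R^2)$, and $\dist_t(\vec\rho_L,\vec\rho_\infty)\le Ce^{-c\,\Omega(t)}$ for $L\ge8t$. Together with \eqref{final}, this proves parts (ii) and (iii) for large $t$. Bounded values of $t$ are absorbed in $C$.

Finally, if $\vec w_0$ is tempered, then
\[
\lim_{\alpha\to\infty}\limsup_{t\to\infty}\PP\big(\|\vec w_0\|_{\cH^s(B_{3t})}>t^\alpha\big)=0 .
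\]
If $\vec w_0$ is also deterministic, this probability vanishes for some $\alpha$ and all large $t$. Theorem \ref{T:main} follows by Proposition \ref{P:known}.\qed

\appendix

\section{Two facts on finite-dimensional Langevin equations}\label{S:app}

In this appendix constants may depend on $N$ and $L$. The potential $U$ is a polynomial of degree $k$ on $E_N$ with $U(x)\ge c|x|^k-C$. Let $\mathsf E(x,v):=U(x)+\frac12|v|^2$.

\begin{lemma}\label{L:reg}
If $g$ is regular, then $\cP_tg$ and $\cP_t^*g$ are smooth in $(t,x,v)$. Each of their derivatives is $O(e^{\delta\mathsf E})$ for every $\delta>0$, locally uniformly in $t$.
\end{lemma}

\begin{proof}
By It\^o's formula, $\mathsf E_t=\mathsf E_0+t\dim E_N+\mathcal M_t-\frac12\langle\mathcal M\rangle_t$ along a trajectory, where $\mathcal M$ is a continuous local martingale. The exponential martingale inequality gives
\[
\E\exp\Big(\delta\sup_{t\le T}\mathsf E_t\Big)\le Ce^{\delta\mathsf E_0}\qquad\text{for }0<\delta<1 .
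\]
The noise is additive, so the derivatives of the trajectory with respect to its starting point solve linear ordinary differential equations. On $[0,T]$ they are bounded by
\[
C\exp\Big(C\sup_{t\le T}|x_t|^{k-2}\Big)\le C_\delta\exp\Big(\delta\sup_{t\le T}\mathsf E_t\Big).
\]
We may therefore differentiate under the expectation. Time derivatives are given by the Kolmogorov equation. Finally, $\cP_t^*$ is conjugate to $\cP_t$ by the map $v\mapsto-v$.
\end{proof}

\begin{lemma}\label{L:jar}
The solution of \eqref{phi} with $\Law(\vec\phi(t_0))=\vec\mu^N$ satisfies \eqref{jar}.
\end{lemma}

\begin{proof}
It suffices to treat non-negative $\cO\in C_c^\infty(E_N^2)$. First multiply $\cV_{t'}$ by a smooth cutoff in $\phi$ with compact support. The drift then has bounded derivatives. Let $\mathcal G_{t'}$ be the generator at time $t'$, and let
\[
F(t',\cdot):=\E\Big[\exp\Big(-\int_{t'}^t(\partial_\tau\cV_\tau)(\phi(\tau))\,d\tau\Big)\cO(\vec\phi(t))\ \Big|\ \vec\phi(t')=\cdot\ \Big].
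\]
By the Feynman--Kac formula, $F$ is a classical solution of $\partial_{t'}F+\mathcal G_{t'}F=(\partial_{t'}\cV_{t'})F$ with bounded spatial derivatives. The measure $e^{-\cV_{t'}}\vec\mu^N$ is stationary for $\mathcal G_{t'}$. Hence $\int F(t',\cdot)e^{-\cV_{t'}}d\vec\mu^N$ does not depend on $t'$. Comparing $t'=t_0$ with $t'=t$ gives \eqref{jar} with equality.

Now remove the cutoff. The right-hand side is eventually constant. The solution of \eqref{phi} does not explode, so Fatou's lemma applies to the left-hand side.
\end{proof}

\end{document}
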